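\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rank}{rank}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
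\newtheorem{example}[proposition]{Example}

\title{Parametrizing algebras of every rank over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge4$ and every base scheme, we parametrize commutative algebras of rank $n$ with a resolvent by self-dual complexes on a $\PP^{n-2}$-bundle. The case $n=4$ is Wood's theorem on quartic algebras with cubic resolvents. The complexes must satisfy explicit associativity equations, and these hold automatically if $n=4$ or if the complex is generically exact. A Gorenstein algebra has exactly one resolvent, and an order of any rank over a Dedekind domain has at least one. The latter result proves a conjecture of Fisher and Radi\v{c}evi\'c. We also prove that all rings of rank $n$ have resolvents if and only if $n\le7$, and that Bhargava's discriminant relation can be achieved for all orders, locally and after a finite extension, if and only if $n\le9$.
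\end{abstract}

\section{Introduction}

\subsection{Definitions and main results}

Fix $n\ge4$ and a scheme $S$, and write $\OO=\OO_S$. By an \emph{$n$-ic algebra} we mean a commutative $\OO$-algebra $A$ whose underlying module is locally free of rank $n$. It has \emph{type at most $r$} if the $A$-module $\omega=A^*$ is generated by $r$ elements locally on $\Spec A$. The algebras of type $1$ are the Gorenstein ones. Put
\[
\beta_i=n\binom{n-2}{i}-\binom{n}{i+1},\qquad \eps=(-1)^{(n-2)(n-3)/2}.
\]
An \emph{$n$-ic complex} over $S$ consists of
\begin{itemize}
\item a locally free module $L$ of rank $n-1$, with dual $E$ and determinant $D$;
\item a graded module $M=M_1\oplus\dots\oplus M_{n-3}$ over the exterior algebra $\Lambda L$, with $M_i$ locally free of rank $\beta_i$;
\item a quadratic map $\phi:L\to M_1$ with $x\phi(x)=0$ for $x\in L$;
\item perfect pairings $M_i\times M_{n-2-i}\to D$ with $\pair vu=\eps\pair uv$ and $\pair{xu}{v}=\pair{u}{xv}$, the pairing on $M_{n/2-1}$ being alternating if $4\mid n$.
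\end{itemize}
On $\pi:\PP(E)\to S$, with its tautological section $x$ of $L(1)$, these data form a complex
\[
\FF:\quad 0\to D^{-1}(-n)\xrightarrow{\phi(x)}M_1\otimes D^{-1}(2-n)\xrightarrow{x}\cdots\xrightarrow{x}M_{n-3}\otimes D^{-1}(-2)\xrightarrow{\pair{\phi(x)}{-}}\OO_{\PP(E)}.
\]
We call it \emph{nondegenerate} if on every fiber of $\pi$ it is exact except at the right end.

A \emph{resolvent} of an $n$-ic algebra $A$ is an $n$-ic complex with $L=A/\OO$ such that
\begin{equation}\label{E:res}
\pair{\phi(y)}{\xi\phi(z)}=y\wedge\xi\wedge z\wedge yz\qquad(y,z\in L,\ \xi\in\Lambda^{n-4}L).
\end{equation}
The right side does not depend on the lifts used to form $yz$. For $n=4$, a complex is a quadratic map from a rank $3$ module to a rank $2$ module, with an isomorphism of their determinants. This is a double ternary quadratic form in the sense of Wood \cite{W}, and \eqref{E:res} is the identity that defines a cubic resolvent.

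For every $n$-ic complex, \eqref{E:res} can be solved uniquely for a commutative multiplication modulo constants (Section~\ref{S:table}). The complex is \emph{associative} if this multiplication comes from an $n$-ic algebra. This amounts to explicit polynomial equations in the coefficients of the complex.

\begin{theorem}\label{T:main}
Let $n\ge4$.
\begin{enumerate}
\item Forgetting the algebra is an isomorphism from the stack of $n$-ic algebras with resolvents to the stack of associative $n$-ic complexes, which is closed in the stack of all $n$-ic complexes. Thus the two groupoids over any scheme $S$ are equivalent, compatibly with base change.
\item If $n=4$, every complex is associative. For all $n$, a complex is associative if it is nondegenerate over a schematically dense open subset of $S$.
\item An $n$-ic algebra of type at most $2$ has a resolvent, unique up to unique isomorphism. The stack of Gorenstein $n$-ic algebras, with no further data, is isomorphic to the stack of all nondegenerate $n$-ic complexes.
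\end{enumerate}
\end{theorem}

For $n=4$, parts (1) and (2) are the main theorem of \cite{W}. Our second theorem says which algebras occur. It is stated in terms of the maps
\begin{equation}\label{E:kappa}
\kappa_i:\Lambda^iL\otimes A\to\Hom(A,\Lambda^{i+1}L),\qquad \xi\otimes a\mapsto(b\mapsto\xi\wedge ab).
\end{equation}

\begin{theorem}\label{T:exist}
Let $S$ be an integral regular Noetherian scheme of dimension at most $2$, with function field $K$. An $n$-ic algebra $A$ over $S$ has a resolvent if and only if
\begin{equation}\label{E:rank}
\rank_K\kappa_i\le n\binom{n-2}{i}\qquad(1\le i\le n-3).
\end{equation}
This holds if $A_K$ has type at most $2$, and also if $A_{\bar K}$ is smoothable. All $n$-ic algebras over $\Z$ have resolvents if and only if $n\le7$.
\end{theorem}

An \emph{order} is an $n$-ic algebra over a domain whose generic fiber is \'etale.

\begin{corollary}\label{C:FR}
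Every order of rank $n$ over $\Z$ comes from an $n$-ic complex over $\Z$ that is nondegenerate over $\Q$. There are finitely many such complexes up to isomorphism, and exactly one if the order is maximal. In particular, every order arises from a minimal free resolution with integer coefficients, as Fisher and Radi\v{c}evi\'c conjectured \cite[end of \S3]{FR}.
\end{corollary}

Bhargava's resolvents have one more property: their discriminants are determined by that of the ring. Here is its form for general $n$. Let $R$ be a discrete valuation ring and let $A\subset A^0=R^n$ be an order. A resolvent $M$ of $A$ and the resolvent $M^0$ of $A^0$ are lattices in the same vector space, by Theorem~\ref{T:main}(3). Borrowing a word from O'Dorney \cite{O5}, we call $M$ \emph{numerical} if, for all $i$,
\[
[M_i^0:M_i]=k_i\,[A^0:A],\qquad k_i=(i+1)\binom{n-2}{i}-\binom{n-1}{i},
\]
where brackets denote relative length. An order that is not generically split is tested after an extension that splits it. For $n=4$ we have $k_1=1$, and for $n=5$ we have $k_2=3$. These are the exponents in the discriminant relations of \cite{B3,B4}.

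\begin{theorem}\label{T:num}
Let $R$ be a discrete valuation ring. If $n\le9$, every order of rank $n$ over $R$ has a numerical resolvent over some finite extension of $R$. If $n\ge10$, some order of rank $n$ over $R$ has no numerical resolvent over any finite extension.
\end{theorem}

For $n\le5$ no extension is needed \cite{B3,B4,O4,O5}. We do not know whether one is needed for $6\le n\le9$.

\subsection{Background and previous work}

Bhargava parametrized quartic and quintic rings with resolvents over $\Z$ and proved that resolvents always exist \cite{B3,B4}. Wood \cite{W} extended the quartic parametrization to all base schemes and constructed the algebra by hypercohomology. O'Dorney \cite{O4,O5} treated ranks $4$ and $5$ over Dedekind domains. The cases $n=4,5$ of \eqref{E:res} come from these papers. As in \cite{O5}, our resolvents are modules with multilinear structure and are not required to be rings.

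Casnati and Ekedahl \cite{CE} showed that a Gorenstein cover of any degree has a resolution with the shape of $\FF$. Landesman, Vakil and Wood \cite{LVW} extended this to arbitrary bases and parametrized Gorenstein covers of degree at most $5$. The closest work for general $n$ is that of Fisher and Radi\v{c}evi\'c \cite{FR}. From the minimal free resolution of $n$ points in general position they compute structure constants for the ring of functions on the points, and their formulas are coefficients of \eqref{E:res}. Besides making the conjecture in Corollary~\ref{C:FR}, they ask for a class of degenerate resolutions that accounts for degenerate rings when $n>5$. Associative complexes form such a class, and Theorem~\ref{T:exist} says exactly which rings it reaches.

The maps $\kappa_i$ are Koszul flattenings in the sense of Landsberg and Ottaviani \cite{LO}. Our proof of associativity uses Strassen's commutator argument \cite{St} and the familiar passage from commuting operators to an algebra (see \cite{LM}). Ranks of such maps obstruct smoothability in \cite{CEVV,EV,DM}. Our main observation is that a resolvent is a self-dual factorization of a subquotient of the $\kappa_i$.

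For $n\ge6$ the coefficients of an $n$-ic complex are not free parameters. This cannot be avoided, since the stack of Gorenstein algebras is then singular \cite{CN}. We make no claim about counting number fields.

Section~\ref{S:table} obtains a multiplication table from a complex. Section~\ref{S:res} relates resolvents to the $\kappa_i$, and Section~\ref{S:geom} constructs the algebra geometrically. The three theorems are proved in Sections~\ref{S:main}, \ref{S:exist} and~\ref{S:num}.

\medskip\noindent\textbf{Notation.}
We write $\Gamma^dL$ for the symmetric tensors in $L^{\otimes d}$, and $\PP(E)=\Proj\Sym E$. A quadratic map on $L$ is a linear map on $\Gamma^2L$, evaluated at $x\otimes x$. Identities between polynomial maps must hold after every base change. For $\xi\in\Lambda^iL$, the reversal of $\xi$ is $\xi^t=(-1)^{i(i-1)/2}\xi$. For lattices in a common vector space over the fraction field of a discrete valuation ring $R$, we write $[X:Y]$ for the length of $X/(X\cap Y)$ minus the length of $Y/(X\cap Y)$. A \emph{finite extension} of $R$ is a discrete valuation ring dominating $R$ whose fraction field is finite over that of $R$.

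\section{The multiplication table of a complex}\label{S:table}

A \emph{prealgebra} on $L$ is an extension $0\to\OO\to A\to L\to0$, written $a\mapsto\bar a$, with a symmetric bilinear map $\mu:A\times A\to L$ such that $\mu(1,a)=\bar a$. It is \emph{associative} if $\mu$ lifts to a commutative associative product on $A$ with identity $1$. Isomorphisms of prealgebras on $L$ are required to induce the identity on $\OO$ and on $L$.

\begin{lemma}\label{L:closed}
Such a lift is unique if it exists. There is a closed subscheme of $S$ such that a lift exists over $S'$ exactly when $S'\to S$ factors through it.
\end{lemma}

\begin{proof}
Work locally, with $L$ free and $A=\OO\oplus L$. A lift has the form $yz=c(y,z)+\mu(y,z)$ for $y,z\in L$. The $L$-component of the associative law is
\begin{equation}\label{E:assoc}
\mu(\mu(x,y),z)-\mu(x,\mu(y,z))=c(y,z)x-c(x,y)z.
\end{equation}
Take basis vectors $x,y,z$ with $x\ne z$. The coefficient of $x$ expresses $c(y,z)$ as a polynomial in the coefficients of $\mu$. After this substitution, the commutative and associative laws are polynomial equations in $\mu$. By uniqueness the local lifts glue.
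\end{proof}

Let $\TT(L)$ be the sheaf of maps $T:L\times L\to\Lambda^3L$, quadratic in each variable, such that
\begin{equation}\label{E:T}
z\wedge T(y,z)=0,\qquad T(z,y)=-T(y,z),\qquad T(z,z)=0.
\end{equation}
A prealgebra gives the section $T(y,z)=y\wedge z\wedge\mu(y,z)$.

\begin{lemma}\label{L:T}
Every section of $\TT(L)$ comes from a prealgebra on $L$, unique up to unique isomorphism. For $n\ge5$ the third condition in \eqref{E:T} follows from the other two.
\end{lemma}

\begin{proof}
We may assume that $S$ is affine and $L$ is free. We compute with bihomogeneous elements of $\Lambda L\otimes\OO[y,z]$, where $y,z$ are generic vectors. By exactness of the Koszul complex, an element $w$ of exterior degree $p$ with $y\wedge w=0$ has the form $y\wedge w'$, provided that $p<n-1$ or that $w$ has positive degree in $y$. In particular $w=0$ if $p<n-1$ and $w$ does not involve $y$. The same holds for $z$.

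The first two conditions give $y\wedge T=0$, so $T=y\wedge U$. Then $y\wedge z\wedge U=0$, so $z\wedge U=y\wedge U'$ with $U'$ independent of $y$. Setting $y=z$ gives $z\wedge U'=T(z,z)$. We also have $y\wedge z\wedge U'=0$, which forces $z\wedge U'=0$ if $n\ge5$. This proves the last assertion. For every $n$ we now have $U'=z\wedge a$ for some $a$. Hence $z\wedge(U+y\wedge a)=0$, and $U+y\wedge a=z\wedge m$ with $m:L\times L\to L$ bilinear. Thus $T=y\wedge z\wedge m$.

Suppose next that $m'$ is bilinear and $y\wedge z\wedge m'=0$. Then $z\wedge m'=y\wedge a'$ with $a'$ independent of $y$. Since $y\wedge z\wedge a'=0$, we get $z\wedge a'=0$, so $a'=-\ell'(z)z$ with $\ell'\in E$. Now $z\wedge(m'-\ell'(z)y)=0$, and therefore
\[
m'(y,z)=\ell(y)z+\ell'(z)y
\]
for unique $\ell,\ell'\in E$. By skew-symmetry of $T$ this applies to $m(y,z)-m(z,y)$, and there $\ell'=-\ell$. So $\mu(y,z)=m(y,z)-\ell(y)z$ is a symmetric solution. Two symmetric solutions differ by $\ell(y)z+\ell(z)y$ for a unique $\ell$. This is exactly the effect of changing the splitting of $\OO\oplus L$ by $\ell$.
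\end{proof}

The proof identifies $\TT(L)$ with $\Hom(\Sym^2L,L)/E$. This sheaf is locally free and its formation commutes with base change.

\begin{proposition}\label{P:pre}
For every $n$-ic complex there is a prealgebra on $L$, unique up to unique isomorphism, with $\pair{\phi(y)}{\xi\phi(z)}=y\wedge\xi\wedge z\wedge\mu(y,z)$.
\end{proposition}

\begin{proof}
Define $T$ by $\pair{\phi(y)}{\xi\phi(z)}=(-1)^n\xi\wedge T(y,z)$ for $\xi\in\Lambda^{n-4}L$. From $z\phi(z)=0$ we get $z\wedge T=0$. Since $\eps\xi^t=-\xi$ in degree $n-4$, we have
\[
\pair{\phi(z)}{\xi\phi(y)}=\eps\pair{\phi(y)}{\xi^t\phi(z)}=-\pair{\phi(y)}{\xi\phi(z)}.
\]
For $n=4$ the pairing is alternating, so $T(z,z)=0$. Now apply Lemma~\ref{L:T}.
\end{proof}

We call this \emph{the prealgebra of the complex}. The complex is associative when its prealgebra is.

Suppose that we have all the data of a complex, except that the ranks are $r_i\le\beta_i$, with $r_{n/2-1}$ even if $n$ is even. Since $\beta_{n/2-1}$ is also even, we can \emph{pad} the data to an $n$-ic complex by adding free modules with hyperbolic pairings on which $L$ acts by zero. The prealgebra does not change.

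\begin{example}
For $n\ge6$ not every complex is associative. Let $L$ have basis $v_1,\dots,v_{n-1}$, and put
\[
M_i=\Lambda^i(L/\OO v_1)\otimes\OO^2,\quad \phi(y)=y\otimes(y_1,y_2),\quad \pair{\xi\otimes a}{\eta\otimes b}=(a_1b_2+a_2b_1)\,\xi^t\wedge\eta\wedge v_1.
\]
We have $2\binom{n-2}{i}\le\beta_i$, because $n(n-1)\le2(n-2)^2\le(n-2)(i+1)(n-1-i)$. So we can pad. The prealgebra is $\mu(y,z)=(y_1z_2+y_2z_1)v_1$. With $y=z=v_2$, equation \eqref{E:assoc} requires $c(v_2,v_2)=1$ for $x=v_1$ and $c(v_2,v_2)=0$ for $x=v_3$.
\end{example}

\section{Resolvents}\label{S:res}

\subsection{The pairing of a prealgebra}

Let $A$ be a prealgebra, and let $i+j=n-2$ with $i,j\ge0$. Pair $\Lambda^iL\otimes A$ with $\Lambda^jL\otimes A$ by
\[
\kappa(\xi\otimes a,\eta\otimes b)=\xi^t\wedge\eta\wedge\mu(a,b)\in D.
\]
This pairing is $\eps$-symmetric, and left multiplication by $x\in L$ is self-adjoint. Up to sign, the associated map $\Lambda^iL\otimes A\to\Hom(\Lambda^jL\otimes A,D)$ is the map $\kappa_i$ of \eqref{E:kappa}.

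Let $Z_i$ be the kernel of $\Lambda^iL\otimes A\to\Lambda^{i+1}L$, $\xi\otimes a\mapsto\xi\wedge\bar a$. It contains $Y_i=\Lambda^iL\otimes1$, and we put
\[
P_i=Z_i/Y_i=\ker(\Lambda^iL\otimes L\to\Lambda^{i+1}L).
\]
The dual Koszul complex
\[
\Lambda^{i-2}L\otimes\Gamma^3L\to\Lambda^{i-1}L\otimes\Gamma^2L\to\Lambda^iL\otimes L\to\Lambda^{i+1}L\to0
\]
is exact. So the $\Lambda L$-module $\bigoplus P_i$ is generated by $P_1=\Gamma^2L$, subject only to the identity $z\cdot(z\otimes z)=0$. We write $P$ for its quotient $P_1\oplus\dots\oplus P_{n-3}$.

\begin{lemma}\label{L:theta}
The pairing $\kappa$ induces pairings $\theta:P_i\times P_j\to D$, alternating on $P_{n/2-1}$ if $4\mid n$.
\begin{enumerate}
\item The maps $\theta_i:P_i\to\Hom(P_j,D)$ and $\kappa_i$ have canonically isomorphic kernels and cokernels. Over a field, $\rank\theta_i=\rank\kappa_i-\binom n{i+1}$.
\item If $A$ is the prealgebra of a complex $M$, then $\phi$ extends uniquely to a $\Lambda L$-linear map $\Phi:P\to M$, and $\theta(p,p')=\pair{\Phi p}{\Phi p'}$.
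\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mu(1,b)=\bar b$, the module $Y_i$ is orthogonal to $Z_j$ and pairs perfectly with the quotient $\Lambda^{j+1}L$. The same holds with $i$ and $j$ exchanged. Thus $\theta$ is defined. Moreover $\kappa_i$ carries the filtration $Y_i\subset Z_i\subset\Lambda^iL\otimes A$ to the dual of the corresponding filtration in degree $j$. On the graded pieces it induces an isomorphism, $\theta_i$, and an isomorphism. The outer pieces have total rank $\binom{n-1}{i}+\binom{n-1}{i+1}=\binom{n}{i+1}$, which gives (1).

The elements $\xi\wedge z\otimes z$ span $P_i$ locally, and in the middle degree they are isotropic. If $4\mid n$ then $\eps=-1$, so $\theta$ is alternating there. The map $\Phi$ exists by the presentation above. By self-adjointness it suffices to check the formula in (2) for $p=y\otimes y$ and $p'=\xi\wedge z\otimes z$, where it is Proposition~\ref{P:pre}.
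\end{proof}

Now let $A$ be an algebra. Then $E\subset\omega$ generates $\omega$ over $A$. Indeed, on a fiber the annihilator in $A$ of the subspace $AE$ is an ideal consisting of scalars, hence is zero. Let $e\in L\otimes\omega=\Hom(A,L)$ be the projection. The map $\kappa_i$ is $A$-linear, and it is exterior multiplication by $e$:
\[
\kappa_i=-\wedge e:\ \Lambda_A^i(L\otimes A)\to\Lambda_A^{i+1}(L\otimes A)\otimes_A\omega.
\]
Over a local ring, two surjections from a finite free module onto the same module differ by an automorphism. So if $A$ is a finite product of local rings and $\lambda_1,\dots,\lambda_r$ generate $\omega$, with $r\le n-1$, then $L\otimes A$ has an $A$-basis $f_1,\dots,f_{n-1}$ such that
\begin{equation}\label{E:e}
e=f_1\otimes\lambda_1+\dots+f_r\otimes\lambda_r.
\end{equation}

\subsection{Algebras of type at most two}

\begin{proposition}\label{P:type2}
If $A$ has type at most $2$, the image of $\kappa_i$ is a subbundle of rank $n\binom{n-2}{i}$. The module $P/\ker\theta$ is a resolvent of $A$, and every resolvent of $A$ is uniquely isomorphic to it.
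\end{proposition}

\begin{proof}
The first assertion can be checked over the henselizations of the local rings of $S$. There we have \eqref{E:e} with $r=2$. Decompose the exterior algebra according to the monomials in $f_3,\dots,f_{n-1}$. Up to signs, $\kappa_i$ is then a direct sum of zero maps, of $\binom{n-3}{i-1}$ copies of the surjection $A^2\to\omega$ given by $\lambda_1,\lambda_2$, and of $\binom{n-3}{i}$ copies of its $\OO$-linear dual $A\to\omega^{\oplus2}$. Each nonzero summand has as image a subbundle of rank $n$, which proves the assertion.

By Lemma~\ref{L:theta}(1), the image of $\theta_i$ is a subbundle of rank $\beta_i$. Hence $P/\ker\theta$, with $\phi(y)=y\otimes y$, is a resolvent. If $M$ is any resolvent, then $\theta_i$ factors through $\Phi:P_i\to M_i$, and $M_i$ has rank $\beta_i$. So $\Phi$ is surjective on fibers, hence surjective. Since the pairings on $M$ are perfect, $\ker\Phi=\ker\theta$. Any isomorphism of resolvents commutes with $\Phi$, so it is unique.
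\end{proof}

\begin{remark}
For these algebras $M_1$ comes from a resolvent ring of the classical kind. The cokernel of the transpose $\Lambda^2E\otimes A\to E\otimes\omega$ of $\kappa_1$ is $\Sym_A^2\omega$, so this module is locally free of rank $n$ over $\OO$. Its dual is the ideal $J\subset\Gamma^2A$ of tensors killed by every $a\otimes1-1\otimes a$. The algebra $\Gamma^2A/J$ has rank $\binom n2$, and $M_1$ is its quotient by the span of $1$ and the elements $a\otimes1+1\otimes a$. For $A=\OO^n$, the element $\phi(a)$ is the class of $(a_ra_s)_{r<s}$.
\end{remark}

\subsection{A criterion for associativity}

For a prealgebra $A$ and $\alpha\in E$, let $B_\alpha:A\to A^*$ be given by the symmetric form $\alpha\circ\mu$. Call $A$ \emph{Gorenstein} if on each geometric fiber some $B_\lambda$ is invertible. For algebras this is the usual notion. Indeed $B_\lambda$ is invertible exactly when $\lambda$ generates $\omega$, and if $\omega$ is cyclic then a general $\lambda\in E$ generates it, because $AE=\omega$.

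\begin{proposition}\label{P:strassen}
If the prealgebra of an $n$-ic complex is Gorenstein, then it is associative.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:closed} we may localize and make faithfully flat base changes. So assume that $S$ is affine and that $B_\lambda$ is invertible for a section $\lambda$ of $E$. The operators $X_\alpha=B_\lambda^{-1}B_\alpha$ are self-adjoint for $B_\lambda$. Let $C$ be the cokernel of the transpose of $\kappa_1$,
\[
\Lambda^2E\otimes A\to E\otimes A^*,\qquad\alpha\wedge\alpha'\otimes a\mapsto\alpha\otimes B_{\alpha'}a-\alpha'\otimes B_\alpha a.
\]
The quotient of $E\otimes A^*$ by the images of the elements $\alpha\wedge\lambda\otimes a$ is identified with $A$ by $\alpha\otimes B_\lambda a\mapsto X_\alpha a$. Hence $C$ is the quotient of $A$ by the images of the commutators $[X_\alpha,X_{\alpha'}]$. The entries of these commutators generate the Fitting ideal $\operatorname{Fitt}_{n-1}(C)$.

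The transpose of $\kappa_1$ is $\kappa_{n-3}$, up to sign and a twist by $D$. By Lemma~\ref{L:theta}, $C$ is therefore also the cokernel of a map to $P_1^*=\Sym^2E$ that factors through $M_1^*$. These modules have ranks $\binom n2$ and $\beta_1=\binom n2-n$. So $\operatorname{Fitt}_{n-1}(C)=0$, and the $X_\alpha$ commute.

Let $A'$ be the algebra of operators that they generate. Since $B_\alpha1=\alpha$, the module $A'\cdot1$ contains $B_\lambda^{-1}E=1^\perp$. Suppose that on some fiber its image is only this hyperplane. Then the orthogonal line, which is spanned by $1$, is stable under $A'$, so the image is that line. This is impossible as $n>2$. Thus $A'\to A$, $X\mapsto X1$, is surjective. It is injective because $A'$ is commutative. It gives $A$ a commutative associative product with identity $1$. For $a=X1$ and $b=X'1$ we have
\[
\alpha(ab)=B_\lambda(X_\alpha1,XX'1)=B_\lambda(X_\alpha a,b)=\alpha(\mu(a,b)),
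\]
so this product lifts $\mu$.
\end{proof}

\section{The geometric construction}\label{S:geom}

\subsection{The complex of a Gorenstein algebra}

The Betti numbers in the next proposition are known \cite{CE}. We include their short computation.

\begin{proposition}\label{P:exact}
Let $A$ be a Gorenstein $n$-ic algebra over a field $k$. Its resolvent, viewed as a complex of graded $\Sym E$-modules, is the minimal free resolution of
\[
\mathcal R=k\oplus E\oplus\omega^{\otimes2}\oplus\omega^{\otimes3}\oplus\cdots,
\]
the tensor powers being taken over $A$. In particular the resolvent is nondegenerate.
\end{proposition}

\begin{proof}
The group $\Tor_p(\mathcal R,k)_{p+q}$ is the homology of
\[
\Lambda^{p+1}E\otimes\mathcal R_{q-1}\to\Lambda^pE\otimes\mathcal R_q\to\Lambda^{p-1}E\otimes\mathcal R_{q+1}.
\]
Since $E$ generates the invertible module $\omega$, these complexes become exact when $\mathcal R_q$ is replaced by $\omega^{\otimes q}$ for all $q\in\Z$. The cycles in $\Lambda^pE\otimes\omega^{\otimes q}$ then have dimension $n\binom{n-2}{p}$. So our group vanishes for $q\ge3$. For $q=0$ it is $k$ if $p=0$, and zero otherwise.

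For $q=2$ it is the quotient of $\Lambda^{p+1}E\otimes\omega$ by $\Lambda^{p+1}E\otimes E$ and the image of $\Lambda^{p+2}E\otimes A$. This is the cokernel of the contraction $\Lambda^{p+2}E\otimes L\to\Lambda^{p+1}E$. It has dimension $1$ if $p=n-2$ and vanishes otherwise.

Let $q=1$. The group vanishes for $p=0$ and for $p\ge n-1$. For $1\le p\le n-2$, the case $q=2$ shows that $\Lambda^pE\otimes E$ and $\Lambda^pE\otimes\omega$ have the same image. So the group has dimension $n\binom{n-2}{p}-\binom{n-1}{p}-\binom{n-1}{p+1}=\beta_p$, and $\beta_{n-2}=0$. Therefore $\mathcal R$ is a quotient of $\Sym E$ whose minimal resolution has the same graded ranks as $\FF$.

By Proposition~\ref{P:type2}, $\Phi$ is surjective. So the quadrics of $\FF$ span a space of dimension $\beta_1$, generated by the functions $y\mapsto y\wedge\xi\wedge z\wedge yz$. Trivialize $\omega$, so that $e$ is an $A$-valued point of $L$. It lifts to the element $\tilde e\in A\otimes\omega$ given by the identity of $A$, and $(z\otimes1)\tilde e=(1\otimes z)\tilde e$. Thus the product of $\tilde e$ and $z$ is a scalar multiple of $\tilde e$, and the quadrics vanish at $e$. By dimension they generate the ideal of $\mathcal R$.

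For $1\le i\le n-4$ the map $M_i\to E\otimes M_{i+1}$ is injective, since it is dual to the surjection $L\otimes M_{n-3-i}\to M_{n-2-i}$. By descending induction on $i$ and a count of dimensions, its image is the full space of linear syzygies, and these generate all syzygies at that step. At the last step the module of syzygies is free on one generator of degree $n$, and $\phi$ is a nonzero element of that degree.
\end{proof}

\subsection{Hypercohomology of an arbitrary complex}

Wood's construction uses the product on the Koszul complex. In general we have no product on $\FF$, but its duality is enough.

Put $M_0=\OO$ and $M_{n-2}=D$, with $\pair1w=w$ and $\pair w1=\eps w$ for $w\in D$. The term of $\FF$ in homological degree $p$ is a twist of $M_{n-2-p}\otimes D^{-1}$, and the differential is self-adjoint. For $u$ in degree $p$ and $v$ in degree $q=n-2-p$, put
\[
\sigma(u,v)=\eps(-1)^{p(p-1)/2}\pair uv.
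\]
The signs make $\sigma$ a chain map $\FF\otimes\FF\to D^{-1}(-n)[n-2]$. It satisfies $\sigma(v,u)=(-1)^{pq}\sigma(u,v)$, and $\sigma(1,-)$ is the projection to the left term.

The inner terms of $\FF$ have no cohomology along $\pi$. The left term is $\omega_\pi(-1)$, whose only direct image is $R^{n-2}\pi_*\omega_\pi(-1)=L$. So $H=H^0R\pi_*\FF$ is an extension
\[
0\to\OO\to H\to L\to0
\]
whose formation commutes with base change. The cup product followed by $\sigma$ is a symmetric map $\mu_H:H\times H\to L$ that makes $H$ a prealgebra.

\begin{lemma}\label{L:X}
If $\FF$ is nondegenerate, it resolves the structure sheaf of a finite flat Gorenstein $S$-scheme $X$. In that case $H=\pi_*\OO_X$, and $\mu_H$ is the product of this algebra modulo constants.
\end{lemma}

\begin{proof}
Exactness on fibers implies that $\FF$ resolves $\OO_X$ for a closed subscheme $X$ that is flat over $S$. On each fiber, the duality $\sigma$ shows that $\mathcal{E}xt^p(\OO_X,\omega_\pi)$ is $\OO_X(1)$ for $p=n-2$ and zero otherwise. So the fibers of $X$ are finite and Gorenstein. The homology sheaves of $\FF\otimes\FF$ are quasi-coherent on $X$, which is affine over $S$. Hence $H^0R\pi_*(\FF\otimes\FF)=\pi_*\OO_X$, and the cup products $a\cup b$ and $1\cup ab$ are equal. Thus $\mu_H(a,b)=\overline{ab}$.
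\end{proof}

\begin{theorem}\label{T:geom}
After multiplying $H\to L$ and $\mu_H$ by a sign that depends only on $n$, the prealgebra $H$ is the prealgebra of the complex, for every $n$-ic complex over every scheme.
\end{theorem}

\begin{proof}
Let $T$ and $T_H$ be the sections of $\TT(L)$ given by the two prealgebras. The construction of $H$ uses neither the ranks of the $M_i$ nor the perfectness of the pairings. So it also applies to $(P,\theta)$, which depends only on $T$. The map $\Phi$ induces a chain map that respects $\sigma$ and is the identity on both end terms. Therefore $T_H$ depends only on $T$.

Applying the construction to $(P,\theta)$ for an arbitrary section $T$, we obtain a $\GL_{n-1}$-equivariant endomorphism $T\mapsto T_H$ of the affine space $\TT(\Z^{n-1})$. Scalars act on this space with weight $-1$, so the endomorphism is linear. By Pieri's rule, $\Hom(\Sym^2L,L)/E$ is absolutely irreducible over $\Q$. Hence $T_H=cT$ for an integer $c$.

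Over any field $k$, the resolvent of $k^n$ is nondegenerate by Proposition~\ref{P:exact}. Its $H$ is then Gorenstein by Lemma~\ref{L:X}. On the other hand, the zero section of $\TT(L)$ corresponds to $k\oplus L$ with $L^2=0$, which is not Gorenstein. So $c$ is nonzero in every field, and $c=\pm1$. Multiplying $H\to L$ and $\mu_H$ by $c$ replaces $T_H$ by $cT_H=T$. Lemma~\ref{L:T} finishes the proof.
\end{proof}

For $n=4$, the complex $\FF$ is the Koszul complex of two conics, and $\sigma$ is its product followed by the projection to the left term. So $H$ is the algebra constructed in \cite[\S4]{W}.

\section{Proof of the main theorem}\label{S:main}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Proposition~\ref{P:pre}, a complex is a resolvent of $A$ exactly when its prealgebra is the one underlying $A$. By that proposition and Lemma~\ref{L:closed}, such an $A$ exists exactly when the complex is associative, this is a closed condition, and $A$ is unique up to a unique isomorphism inducing the identity on $L$. In particular every isomorphism of associative complexes lifts uniquely to the algebras. All of this commutes with base change, which proves (1).

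A nondegenerate complex is associative, with Gorenstein algebra, by Lemma~\ref{L:X} and Theorem~\ref{T:geom}. A closed subscheme that contains a schematically dense open subscheme is all of $S$. This proves the second assertion of (2). For $n=4$, every complex is locally a pullback of the universal pair of conics over a polynomial ring in twelve variables over $\Z$. That base is integral, and its nondegenerate locus is open and nonempty. So the universal complex is associative, and hence so are all others.

The first assertion of (3) is Proposition~\ref{P:type2}. The second follows from the first, from (1), from the previous paragraph, and from Proposition~\ref{P:exact}.
\end{proof}

Together with Proposition~\ref{P:strassen}, this gives a test for nondegeneracy that can be read off from the coefficients.

\begin{corollary}
An $n$-ic complex is nondegenerate if and only if the form $\det B_\lambda$, of degree $n$ in $\lambda\in E$, is a nonzero polynomial on every fiber. \qed
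\end{corollary}

\begin{remark}
A cubic resolvent in \cite{W} includes a cubic algebra $C$ with $C/\OO=M_1$. It is required to be the algebra of the binary cubic form $\operatorname{Det}(\phi)$, so by \cite[Theorem~2.1]{W} it is determined by the other data up to unique isomorphism. Thus the case $n=4$ of Theorem~\ref{T:main} is \cite[Theorem~1.1]{W}. For $n=5$, a quadruple of alternating $5\times5$ matrices gives a complex in which $\phi$ is the vector of sub-Pfaffians. These complexes are all associative, by the argument used for $n=4$.
\end{remark}

\section{Construction of resolvents}\label{S:exist}

Let $A$ be an $n$-ic algebra over a field $K$. Then $V=P/\ker\theta$ is a graded $\Lambda L$-module with perfect pairings.

\begin{lemma}\label{L:lagr}
There is a graded submodule $W\subset V$ with $W^\perp=W$.
\end{lemma}

\begin{proof}
Put $m=n/2-1$. Take $W_i=0$ for $i<m$ and $W_i=V_i$ for $i>m$. For $n$ odd we are done. For $n$ even we need a subspace of $V_m$ that is Lagrangian, that is, equal to its orthogonal.

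If $A=K\oplus L$ with $L^2=0$, then $V=0$. Otherwise the socle of each local factor of $A$ has length at most $n-2$, so we have \eqref{E:e} with $r=n-2$. Let $U$ be the $A$-span of $f_1,\dots,f_{n-2}$. Then
\[
\Lambda^mL\otimes A=\Lambda_A^mU\ \oplus\ f_{n-1}\wedge\Lambda_A^{m-1}U.
\]
The pairing $\kappa(u,v)$ is the value of $u^t\wedge v\wedge e\in D\otimes\omega$ at $1\in A$. The first summand is isotropic because $\Lambda_A^{n-1}U=0$, and the second because $f_{n-1}\wedge f_{n-1}=0$. Their images span the nondegenerate quotient by $\ker\kappa_m$, so both are Lagrangian there.

Let $W'$ be one of these images, and let $Y$ be the image of $Y_m$. The proof of Lemma~\ref{L:theta} identifies $V_m$ with $Y^\perp/Y$. The subspace $Y+(W'\cap Y^\perp)$ has orthogonal $Y^\perp\cap(W'+Y)$, which equals it by the modular law. Its image in $V_m$ is the required Lagrangian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exist}]
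By Lemma~\ref{L:theta}, condition \eqref{E:rank} says that $\rank_K\theta_i\le\beta_i$, and this is necessary for a resolvent to exist.

Conversely, assume \eqref{E:rank}. Form $V$ and $W$ for $A_K$, and regard them as constant sheaves on $S$. Let $I\subset V$ be the image of $P$, and let $I^\vee=\{v\in V:\pair vI\subset D\}$. These are coherent graded $\Lambda L$-modules that span $V$, and $I\subset I^\vee$. Put
\begin{equation}\label{E:lattice}
M'=I+(I^\vee\cap W).
\end{equation}
At a point of codimension one the local ring is a discrete valuation ring. There $I^{\vee\vee}=I$, and $I^\vee\cap W$ is a direct summand of $I^\vee$. So at such a point
\[
(M')^\vee=I^\vee\cap(I+W^\perp)=I+(I^\vee\cap W)=M'.
\]
Let $M\subset V$ be the reflexive hull of $M'$. It is locally free, since $S$ is regular of dimension at most $2$. It is stable under $L$, and its pairings are $D$-valued and perfect, because these conditions can be checked in codimension one. The map $\phi(y)=y\otimes y$ has values in $I_1\subset M_1$. All the required identities hold because they hold over $K$. Finally, $\rank M_i\le\beta_i$, and for even $n$ the middle rank is even by Lemma~\ref{L:lagr}. Padding $M$ gives a resolvent.

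If $A_K$ has type at most $2$, then \eqref{E:rank} holds by Proposition~\ref{P:type2}. Since \eqref{E:rank} is a closed condition on multiplication tables, it also holds for smoothable algebras, that is, for limits of $\bar K^n$. Over an algebraically closed field of characteristic $0$, every algebra of dimension at most $7$ is smoothable \cite[Theorem~1.1]{CEVV}. So all $n$-ic algebras over $\Z$ have resolvents when $n\le7$.

For $n\ge8$ we use an algebra with Hilbert function $(1,4,3)$, of the kind studied in \cite{IE,CEVV}. Let $A'=\Z\oplus\Z^4\oplus\Z^3$ be graded in degrees $0,1,2$, with the product $\Z^4\times\Z^4\to\Z^3$ given by the symmetric matrices
\[
Q_1=1,\qquad Q_2=\operatorname{diag}(1,0,1,0),\qquad Q_3=\begin{pmatrix}0&1\\1&0\end{pmatrix}\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Take $A=A'\times\Z^{n-8}$. We compute $\ker\kappa_1$ over $\Q$, one factor at a time, using \eqref{E:e}. Each factor $\Q$ contributes dimension $1$. The dual of $A'_\Q$ is generated by the three coordinates $\lambda_r$ in degree $2$. So this factor contributes the triples $(a_1,a_2,a_3)$ in $A'_\Q$ with $a_r\lambda_s=a_s\lambda_r$ for all $r,s$.

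In degree $0$ there are no nonzero solutions. In degree $2$ the solutions are the symmetric $3\times3$ matrices. In degree $1$ the equations are $Q_sa_r=Q_ra_s$. They give $a_r=Q_ra_1$ and $[Q_2,Q_3]a_1=0$, and the commutator is invertible. Hence $\dim\ker\kappa_1=n-2$. Condition \eqref{E:rank} requires $\dim\ker\kappa_1\ge n$, so $A$ has no resolvent.
\end{proof}

This example has type $3$ over $\Q$, so the bound on the type in Theorem~\ref{T:main}(3) is sharp. The proof also shows that it is not a limit of Gorenstein algebras. It is therefore missed by every parametrization in which the objects with Gorenstein algebra are dense.

\begin{proof}[Proof of Corollary~\ref{C:FR}]
An order $A$ has a resolvent by Theorem~\ref{T:exist}. By Proposition~\ref{P:type2}, every resolvent is a lattice in $V$ between $I$ and $I^\vee$, so there are finitely many. Maximal orders are Gorenstein, so they have only one.

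By Proposition~\ref{P:exact}, a resolvent becomes over $\Q$ the minimal free resolution of the $n$ points $\Spec A_\Q$, embedded by $E$. The trace form identifies $E_\Q$ with the elements of trace zero, so this is the embedding used in \cite{FR}. Fisher and Radi\v{c}evi\'c attach to this integral resolution a ring $B'$. By \cite[Theorems~3.1 and~5.2]{FR}, the section of $\TT(L)$ defined by $B'$ is a rational multiple of the nonzero section defined by $A$. By \cite[Table~3.1]{FR}, its coordinates are, up to sign, the coefficients of the left side of \eqref{E:res}. The multiple is therefore $\pm1$, and $B'\cong A$ by Lemmas~\ref{L:closed} and~\ref{L:T}.
\end{proof}

\section{The discriminant relation}\label{S:num}

In this section $R$ is a discrete valuation ring with fraction field $K$, and $A\subset A^0=R^n$ is an order. We put $\delta=[A^0:A]$ and let $V$ be the resolvent of $K^n$. For any resolvent $M$ of $A$ and $i+j=n-2$, duality gives $[M_i^0:M_i]+[M_j^0:M_j]=\beta_i\delta$. Since $k_i+k_j=\beta_i$, the numerical condition needs to be checked only for $i<n/2-1$. In particular it is automatic for $n=4$.

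\begin{lemma}\label{L:num2}
If $A$ has type at most $2$, its resolvent is numerical.
\end{lemma}

\begin{proof}
We may assume that $R$ is complete. For $1\le i\le n-2$ let $N_i=(\Lambda^iL\otimes A)/\ker\kappa_i$, and define $N_i^0$ in the same way from $A^0$. By the proof of Lemma~\ref{L:theta}, $N_i$ has a filtration with quotients $\Lambda^iL$, $M_i$ and $\Lambda^{i+1}L$, where the middle quotient is to be read as $0$ for $i=n-2$. Hence
\begin{equation}\label{E:N}
[N_i^0:N_i]=[M_i^0:M_i]+\binom{n-1}{i}\delta.
\end{equation}
The $A_K$-module $N_1\otimes K$ is free of rank $n-2$. Its $i$th exterior power is $N_i\otimes K$, in which $N_i$ is the image of $\Lambda^i_AN_1$. By \eqref{E:e} with $r=2$, there are a basis $t_1,\dots,t_{n-2}$ of $N_1\otimes K$ and a fractional ideal $\mathfrak a$ such that
\[
N_1=\mathfrak at_1\oplus At_2\oplus\dots\oplus At_{n-2}.
\]
So $N_i$ is the sum of the $\mathfrak at_J$ with $1\in J$ and the $At_J$ with $1\notin J$, where $t_J$ runs over the exterior monomials of degree $i$. Also $N_1^0$ is free over $A^0$, and $N_i^0$ is its $i$th exterior power. Comparing both lattices with $\bigoplus A^0t_J$ gives
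\[
[N_i^0:N_i]=\binom{n-3}{i-1}c+\binom{n-3}{i}\delta
\]
with $c$ independent of $i$. Taking $i=n-2$ in \eqref{E:N} gives $c=(n-1)\delta$. So $[N_i^0:N_i]=(i+1)\binom{n-2}{i}\delta$, and \eqref{E:N} gives $[M_i^0:M_i]=k_i\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:num} for $n\ge10$]
Let $v_1,\dots,v_4$ be a basis of $\Z^4$. The ten vectors
\[
-v_1,\ -v_2,\ v_3,\ v_4,\ v_1-v_2,\ v_2-v_3,\ v_3-v_4,\ v_4-v_1,\ v_1-v_3,\ v_2-v_4
\]
have sum zero, and over no field does a nonzero quadratic form vanish on all of them. Their four coordinate functions, extended by zeros, give $w_1,\dots,w_4\in R^n$. Each $w_r$ has trace zero, and the products $w_rw_s$ span $R^{10}\times0$.

Let $\varpi$ be a uniformizer. Let $A$ be the set of $a\in R^n$ whose first ten coordinates are congruent modulo $\varpi$ and which satisfy $\operatorname{Tr}(aw_r)\in\varpi^2R$ for all $r$. It is a ring, as one sees by writing the first ten coordinates as $c+\varpi v$ with $c\in R$. We have $\delta=9+4=13$.

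Use the trace form to regard $E$ and $E^0=(A^0/R)^*$ as submodules of $K^n$. Then $E^0\cdot E^0=A^0$, and $E$ contains $E^0$ and the elements $\varpi^{-2}w_r$. So $[E\cdot E:A^0]\ge40$. Let $I_1\subset V_1$ be the image of $\Gamma^2L$. By Proposition~\ref{P:exact}, $V_1^*$ is the kernel of $\Sym^2E_K\to K^n$. Thus we have an exact sequence
\[
0\to I_1^*\to\Sym^2E\to E\cdot E\to0,
\]
and likewise for $A^0$. Since $[\Sym^2E:\Sym^2E^0]=n\delta$, and since $M_1\supset I_1$ for every resolvent $M$, we obtain
\[
[M_1^0:M_1]\le[M_1^0:I_1]\le13n-40<13(n-3)=k_1\delta.
\]
A finite extension multiplies $\delta$ and $[M_1^0:I_1]$ by the ramification index, so the strict inequality persists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:num} for $n\le9$]
We may assume that $n\ge5$ and that the order is generically split. We express the problem as one about an orbit, prove that the invariants of the orbit are integral, and then find an integral point on it.

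\emph{The orbit.} Let $h$ be the largest integer less than $n/2-1$. Fix bases for the resolvent of $\Z^n$, and hence for the $V_i$ over every field. Let $\mathcal U\subset\mathbb A_\Z^{n(n-1)}$ be the open subscheme of bases $u=(1,a_1,\dots,a_{n-1})$ of the split algebra. Given $u$, multiply the first basis vector of $V_i$ by $(\det u)^{k_i}$. Let $v(u)$ be the list of coefficients, in these bases and the basis $\bar a_1,\dots,\bar a_{n-1}$ of $L$, of the maps
\[
\Gamma^2L\to V_1,\qquad L\otimes V_i\to V_{i+1}\quad(i<h),\qquad V_h\otimes\Lambda^{n-2-2h}L\otimes V_h\to D.
\]
The last map is $p\otimes\xi\otimes p'\mapsto\pair{p}{\xi p'}$. This defines a morphism $v:\mathcal U\to\VV$, where $\VV$ is a linear representation of $G=\prod_{i\le h}\SL_{\beta_i}$ over $\Z$.

An order $A\subset K^n$ with basis $u$ has a numerical resolvent if and only if $G(K)v(u)$ meets $\VV(R)$. Indeed, $\det u$ has valuation $\delta$. So the second condition says that there are lattices $M_1,\dots,M_h$ with $[M_i^0:M_i]=k_i\delta$ on which the displayed maps are integral. A numerical resolvent provides such lattices. Conversely, given such lattices, let $M_{n-2-i}$ be the dual of $M_i$. If $n$ is even, the lattice $LM_h$ is contained in its dual, and formula \eqref{E:lattice} enlarges it to a self-dual lattice $M_{h+1}$. By self-adjointness the sum of all these lattices is stable under $L$. It is a numerical resolvent.

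\emph{Integrality of invariants.} Let $\mathcal Z$ be the closure of the image of $\mathcal U$ in the affine scheme of multiplication tables whose first basis vector is the identity. The map $\mathcal U\to\mathcal Z$ has finite fibers, so $\mathcal Z$ is integral of dimension $n(n-1)+1$. Its normalization $\widetilde{\mathcal Z}$ in the function field of $\mathcal U$ is finite over $\mathcal Z$. By Lemma~\ref{L:dim} in the appendix, the tables of type at least $3$ form a closed subset of codimension at least $2$ in $\widetilde{\mathcal Z}$.

Let $f\in\Z[\VV]^G$. Over the local ring of $\widetilde{\mathcal Z}$ at a point of codimension one, the universal table is a generically split order of type at most $2$. By Lemma~\ref{L:num2} and the criterion above, $f\circ v$ lies in that local ring. By normality, $f\circ v$ is regular on $\widetilde{\mathcal Z}$. So on $\mathcal U$ it satisfies a monic equation whose coefficients are integer polynomials in the structure constants. Now let $u$ be a basis of any order $A\subset R^n$. Specializing the equation shows that $f(v(u))\in R$.

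\emph{An integral point.} We have shown that $v(u)$ defines an $R$-point of $\Spec\Z[\VV]^G$. For a reductive group scheme $G$, the morphism $[\VV/G]\to\Spec\Z[\VV]^G$ is universally closed (\cite{Se}; see \cite[Main Theorem and \S9]{Al}). So in the pullback of $\VV$ along this $R$-point, the closure of the generic fiber meets the special fiber. That closure is flat and of finite type over $R$. It therefore has a point $v'$ over a finite extension $R'$, say with fraction field $K'$. The points $v'$ and $v(u)$ have the same invariants.

It remains to see that they are conjugate under $G(K')$. A point of $\VV(K')$ gives composite maps $\Psi_i:L^{\otimes(i-1)}\otimes\Gamma^2L\to(K')^{\beta_i}$ for $i\le h$. For $v(u)$ these are surjective over $K'$. Their maximal minors are invariants, so the maps for $v'$ are $g_i\Psi_i$ with $g_i\in\SL_{\beta_i}(K')$. Surjective maps $\Psi_i$ determine the first two kinds of data in $\VV$. The third is determined by its pullback along $\Psi_h$, whose coefficients are again invariants. Hence $v'=(g_i)v(u)$, and $A\otimes R'$ has a numerical resolvent.
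\end{proof}

\section{Appendix: Algebras of type at least three}

\begin{lemma}\label{L:dim}
Let $k$ be an algebraically closed field and let $n\le9$. The algebra structures on $k^n$ that have a given identity element and type at least $3$ form a closed set of dimension at most $n(n-1)-2$.
\end{lemma}

\begin{proof}
The set is closed because the local number of generators of $\omega$ is upper semicontinuous. An algebra $A$ in it has a maximal ideal $\mm$ and a $3$-dimensional subspace $\Sigma\subset\mm$ with $\mm\Sigma=0$. The quotient $A'=A/\Sigma$ has dimension $m=n-3\le6$. In every characteristic there are only finitely many such algebras up to isomorphism \cite{Po}. So we may fix the isomorphism class of $A'$ and its marked maximal ideal. Let $d$ be the embedding dimension of the marked local factor, and let $g$ be the number of relations in a minimal presentation of that factor.

The choice of $\Sigma\subset k^n$ has $3m$ parameters. The structure on $k^n/\Sigma$ has $m(m-1)-\dim\Aut A'$ parameters. Its lifts to $k^n$ are the normalized symmetric $2$-cocycles with values in $\Sigma$. Modulo coboundaries these classify square-zero extensions, which form a space of dimension $3g$. The coboundaries have dimension $3(m-1-d)$. The total number of parameters is
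\[
n(n-1)+3(g-d-3)-\dim\Aut A'.
\]
So it suffices to prove that $\dim\Aut A'\ge3(g-d-3)+2$.

Passing to an initial ideal, we see that $g$ is at most the number of generators of some monomial ideal of colength at most $6$ in $d$ variables that contains no variable. For $d\le2$ this gives $g\le d+2$, and there is nothing to prove. For $d\ge3$ such an ideal omits at most two monomials of degree at least $2$, and inspection gives $g\le\binom{d+1}{2}$. So we need $\dim\Aut A'\ge2,11,23$ for $d=3,4,5$ respectively.

If the maximal ideal of the marked factor has square zero, then $\Aut A'$ contains $\GL_d$, which suffices. Otherwise $d\le4$. Choose a nonzero element of the socle that lies in the square of the maximal ideal. Adding multiples of it to the generators gives a $d$-dimensional group of automorphisms, which settles $d=3$. For $d=4$ the algebra is graded with Hilbert function $(1,4,1)$, and it is defined by a symmetric bilinear form up to scaling. The stabilizer in $\GL_4$ of this point of $\PP^9$ supplies at least $7$ further dimensions, for a total of at least $11$.
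\end{proof}

\end{document}
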